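# Free Borel actions of solvable groups are hyperfinite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every free Borel action of a countable virtually solvable group generates a hyperfinite equivalence relation. We also answer Weiss's question positively, for all Borel actions, for finitely generated metabelian groups and finitely generated amenable linear groups. This includes $\mathbb Z\wr\mathbb Z$ and the lamplighter groups. The starting point is the wall-shifting argument by which Zhu and Wu proved that $\mathbb Z\wr\mathbb Z$ has asymptotic property C.

## 1. Introduction

A Borel equivalence relation on a standard Borel space is *hyperfinite* if it is an increasing union of Borel equivalence relations with finite classes. We call an action hyperfinite if its orbit relation is. Weiss [W] asked in 1984 whether every Borel action of a countable amenable group is hyperfinite.

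**Previous results.** The answer is positive for finitely generated groups of polynomial growth (Jackson–Kechris–Louveau [JKL]), abelian groups (Gao–Jackson [GJ]) and locally nilpotent groups (Schneider–Seward [SS]).

Conley, Jackson, Marks, Seward and Tucker-Drob [CJMST] proved it for polycyclic groups and locally virtually nilpotent groups. They also treated free actions of a class of groups of finite asymptotic dimension, and of increasing unions of these groups. That class contains $\mathbb Z_2\wr\mathbb Z$ and the virtually solvable groups of finite Prüfer rank.

In 2026, Grebík, Marks, Rozhoň and Shinko [GMRS] handled local volume growth $\exp(O(r^\gamma))$ with $\gamma\approx0.1523$. They describe $\mathbb Z\wr\mathbb Z$ as the key next test problem, and note that non-free actions of $\mathbb Z_2\wr\mathbb Z$ were left open by [CJMST].

**New results.**

**Theorem A.** *Every free Borel action of a countable virtually solvable group is hyperfinite.*

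**Theorem B.** *Every Borel action, free or not, of each of the following groups is hyperfinite:*

1. *a finitely generated virtually nilpotent-by-abelian group, in particular a finitely generated metabelian group such as $\mathbb Z\wr\mathbb Z$;*
2. *a finitely generated amenable linear group over any field;*
3. *$\Lambda\wr\mathbb Z^d$ with $\Lambda$ finite.*

To my knowledge, these theorems give the first positive answers for finitely generated groups of infinite asymptotic dimension. We do not settle non-free actions of general solvable groups.

For a finite subset $S$ of a group, let $D_S(r)$ be the set of products of at most $r$ elements of $S\cup S^{-1}$. Call a group $A$ *moderate* if there is an integer $a\ge2$ such that
$$|D_S(r)|\le(3r)^{e(|S|)},\qquad\text{where } e(d)=a^d, \tag{1}$$
for all finite nonempty $S\subseteq A$ and all integers $r\geq1$. Both theorems follow from the next one.

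**Theorem C.** *Let $1=N_0\le N_1\le\dots\le N_\ell=G$ be normal subgroups of a countable group $G$, with every $N_k/N_{k-1}$ moderate. Then every Borel action of $G$ whose stabilizers all lie in $N_1$ is hyperfinite.*

**Method.** Zhu and Wu [ZW, Lemma 3.1] cut finitely many lamp coordinates of $\mathbb Z\wr\mathbb Z$ along walls whose positions are shifted according to other coordinates. A related device appears in Yamauchi [Y]. The union of the walls then has dimension, at an arbitrarily large prescribed scale, bounded in terms of the number of coordinates being cut. Lemma 3.4 is a dynamical version of this idea.

Because the bound does not depend on the scale, the orbit relation is hyperfinite on the points that lie near walls at infinitely many scales (Lemma 4.1). We discard these points. The remaining points are eventually far from all walls, which lets us pass approximately to a quotient group and induct (Section 5).

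We also use ball carving with varying radii (compare [BY]), the method of pessimistic estimators [R], and Cole–Vishkin color reduction [CV, GPS]. The proof of Lemma 4.1 adapts the finite-index arguments of [JKL, CJMST].

**Standard facts.** Let $E$ be a countable Borel equivalence relation on $X$.

* **(F1)** If $X$ is a countable union of invariant Borel sets on which $E$ is hyperfinite, then $E$ is hyperfinite.
* **(F2)** If $E'\subseteq E$ is hyperfinite and each $E$-class contains finitely many $E'$-classes, then $E$ is hyperfinite [JKL, Proposition 1.3].
* **(F3)** A Borel graph of degree at most $\Delta$ has a Borel proper coloring with $\Delta+1$ colors and a Borel maximal independent set [KST].

## 2. Theorem C implies Theorems A and B

**Lemma 2.1.** *Nilpotent groups are moderate. So is any direct sum of copies of one finite group $\Lambda$.*

*Proof.* The free nilpotent group of class $c$ on $d$ generators embeds, by $s_i\mapsto1+X_i$, in the units of $\mathbb Z\langle X_1,\dots,X_d\rangle$ modulo terms of degree greater than $c$ [MKS, Chapter 5]. In a product of at most $r$ factors $(1+X_i)^{\pm1}$, a monomial of degree $k$ has coefficient at most $\binom{r+k-1}{k}\le r^k$ in absolute value. So the $r$-ball has at most $(2r^c+1)^{cd^c}\le(3r)^{c^2d^c}$ elements, which gives (1).

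A subgroup of $\bigoplus\Lambda$ with $d$ generators embeds in $\Lambda^{|\Lambda|^d}$, so its order is at most $3^{|\Lambda|^{2d}}$. ∎

Theorem A follows by taking the derived series of a solvable normal subgroup of finite index.

Each group in Theorem B has a finite-index subgroup $G$ with a moderate normal subgroup $A$ such that $G/A$ is finitely generated abelian. In case 2, this holds because a finitely generated amenable linear group is virtually solvable [T], hence virtually triangularizable over the algebraic closure by the Lie–Kolchin theorem. By (F2) it suffices to treat $G$.

The Borel map $x\mapsto G_xA$ is invariant and has countably many values, because $G/A$ is finitely generated abelian. By (F1) we may assume it has a constant value $P$. Choose $g_1,\dots,g_r$ whose images form a basis of a free abelian subgroup of finite index in $G/P$, and put $G'=\langle A,g_1,\dots,g_r\rangle$.

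Then $G'\cap P=A$, so the stabilizers in $G'$ lie in $A$. By Theorem C, the action of $G'$ is hyperfinite. Finally, $G'P$ has finite index in $G$, and $G'Px=G'AG_xx=G'x$ for every $x$. So (F2) proves Theorem B.

## 3. Constructions for one normal subgroup

In this section $Q$ is a countable group and $A$ is a normal subgroup satisfying (1). The group $Q$ acts on a space $\Omega$, in one of two settings:

* **(B)** a Borel action on a standard Borel space, with all stabilizers contained in $A$;
* **(C)** a free continuous action on a compact metrizable zero-dimensional space.

A set is *tame* if it is Borel in setting (B), or clopen in setting (C). A function on $\Omega$ is tame if it has finite range and tame fibers. A *move* is a map $z\mapsto\phi(z)z$ with $\phi:\Omega\to Q$ tame.

For finite $F\subseteq Q$, let $\Gamma(F)$ be the directed graph with arrows $z\to gz$ for $g\in F$ and $gz\ne z$. It has a tame proper coloring with $2|F|+1$ colors and a tame maximal independent set. In setting (B) this is (F3). In setting (C), partition $\Omega$ into finitely many clopen independent sets and proceed greedily. In both settings, elements of $Q\setminus A$ have no fixed points.

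Every choice below is made by writing the points involved as $gz$, for a base point $z$, and taking the first option in a fixed enumeration. Each choice depends on tame data at finitely many translates of $z$, so the results are tame.

### Markers and colorings

**Lemma 3.1.** *Let $S\subseteq A$ with $1\le|S|\le d$, and let $L\ge1$ be an integer. There are an integer $R\in[L,6L^2]$ and a tame set $M$ such that, for all $z$,*
$$M\cap D_S(R)z\neq\emptyset,\qquad |M\cap D_S(2R)z|\le32^{e(d)}.$$
*Consequently there is a move $\nu$ with $\nu(z)\in D_S(R)z$ and $|\nu(D_S(R)z)|\le32^{e(d)}$ for all $z$.*

*Proof.* Write $D=D_S$ and $e=e(d)$. Let $k$ be least with $5^k\ge3L$. Some $r=5^iL$ with $0\le i<k$ satisfies $|D(5r)|\le25^e|D(r)|$. Otherwise $|D(5^kL)|>25^{ek}\ge(3\cdot5^kL)^e$, contrary to (1).

Put $R=2r\le 6L^2$, and let $M$ be a tame maximal independent set in $\Gamma(D(R))$. If the points $g_iz\in M$ are distinct and $g_i\in D(4r)$, then the sets $D(r)g_i$ are disjoint subsets of $D(5r)$. This proves the bound. Choose $\nu(z)\in M\cap D(R)z$. ∎

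A *$b$-bit coloring* is a tame proper coloring by binary strings of length $b\ge1$.

**Lemma 3.2** (after [CV, GPS]). *Let $F\subseteq Q\setminus A$ be finite and nonempty. Suppose $\Gamma(F)$ has a $b$-bit coloring $\kappa$ with $|\kappa(Fz)|\le u$ for all $z$. Then it has a $u(\lceil\log_2b\rceil+1)$-bit coloring whose value at $z$ depends only on $\kappa(z)$ and the set $\kappa(Fz)$.*

*Proof.* List $\kappa(Fz)$, with repetitions, as $u$ strings. For each one, record the first position where it differs from $\kappa(z)$, together with the bit of $\kappa(z)$ in that position. This record is the new color of $z$.

If $y\in Fz$, then the record of $z$ has an entry that disagrees with $\kappa(y)$. Every entry in the record of $y$ agrees with $\kappa(y)$. So the two records differ. ∎

The point of the next lemma is that its bound does not depend on $F$.

**Lemma 3.3.** *Let $S\subseteq A$ have $d\ge1$ elements, and let $t\in Q\setminus A$. For every finite $F\subseteq\langle S\rangle t\langle S\rangle$, the graph $\Gamma(F)$ has a $2^{10e(2d)}$-bit coloring.*

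*Proof.* For $j\ge0$ put
$$S_j=\{t^ist^{-i}:s\in S,\ 0\le i\le j\},\qquad D_j=D_{S_j},\qquad e_j=e((j+1)d),\qquad u_j=32^{e_{j+1}}.$$
Choose $L_0\ge1$ with $F\subseteq D_0(L_0)tD_0(L_0)$, and set $L_{j+1}=25L_j^2$. Let $b_j$ be least such that $\Gamma_j=\Gamma(D_j(L_j)tD_j(L_j))$ has a $b_j$-bit coloring.

Apply Lemma 3.1 to $S_{j+1}$ and $2L_j$, obtaining $R\le24L_j^2$ and a move $\nu$. Since $R+L_j\le L_{j+1}$, the move $\nu$ sends arrows of $\Gamma_j$ to arrows of $\Gamma_{j+1}$. The out-neighbors of $z$ in $\Gamma_j$ lie in $D_{j+1}(2L_j)tz$, so they have at most $u_j$ images under $\nu$. Pulling back a coloring of $\Gamma_{j+1}$ and applying Lemma 3.2 gives
$$b_j\le u_j(\lceil\log_2b_{j+1}\rceil+1).$$

The degree of $\Gamma_j$ is at most $2(3L_j)^{2e_j}$. With $L_0$ fixed, we have $\log L_j=O(2^j)$ and $e_j\geq 2^j$, so $b_j=O(e_j^2)$. Thus $b_j\le u_j^2$ for all large $j$.

If $b_{j+1}\le u_{j+1}^2$, then $e_{j+2}\le e_{j+1}^2$ gives
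$$b_j\le u_j(10e_{j+2}+1)\le u_j(10e_{j+1}^2+1)\le u_j^2.$$
By downward induction, $b_0\le u_0^2=2^{10e(2d)}$. ∎

### Walls in general position

**Lemma 3.4.** *Let $S\subseteq A$ be finite and nonempty, and put $e=e(|S|)$. For every finite $F\subseteq Q$ there are a tame set $\Sigma$, a move $\omega$, and a move $\pi(z)=\phi(z)z$ with $\phi$ taking values in $\langle S\rangle$, such that:*

1. *$\pi(sz)=\pi(z)$ whenever $s\in S\cup S^{-1}$ and $z,sz\notin\Sigma$;*
2. *$|\omega(Fz\cap\Sigma)|\le2e$ for all $z$.*

*Proof.* Assume $1\in F$, write $D=D_S$, and put
$$S'=\{gsg^{-1}:g\in FF^{-1},\ s\in S\},\qquad\Delta=|F|^2\,32^{e(|S'|)},\qquad J=2e+1.$$
Take $R$ and $M$ from Lemma 3.1 for $S$, with $R$ sufficiently large in terms of $a$, $S$ and $F$. Call the points of $M$ *centers*. We shall choose an integer radius $r(c)\in[R,2R)$ for each center $c$. For $r$ in this range and $0\le j\le J$, define
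$$\Sigma_{c,r}=D(r+1)c\setminus D(r)c,\qquad V_{c,r}=F^{-1}\Sigma_{c,r},\qquad V_c=F^{-1}D(2R)c,$$
$$\alpha_j=|F|(6R)^eR^{-j/2}.$$
Then $V_{c,r}\subseteq V_c$, $|V_c|\le\alpha_0$ and $\alpha_J<1$. Each point lies in at most $\Delta$ of the sets $V_c$. For fixed $c$ the spheres $\Sigma_{c,r}$ are disjoint, so each point lies in $V_{c,r}$ for at most $\Delta$ values of $r$.

*Clusters.* Call centers $c,c'$ *neighbors* if $V_c\cap V_{c'}\ne\emptyset$. A center has at most $\Delta\alpha_0$ neighbors, including itself. The neighbors of $c$ lie in
$$D(2R)FF^{-1}D(2R)c\subseteq\bigcup_{g\in FF^{-1}}D_{S'}(4R)gc.$$
Since $A$ is normal, Lemma 3.1 applies to $S'$ and $L=4R$, giving a move $\nu$. Call the fibers of $\nu|_M$ *clusters*. Their size is bounded by a polynomial in $R$. By the display, the neighbors of any one center lie in at most $\Delta$ clusters.

If two clusters contain neighbors of a common center, their $\nu$-values differ by an element of a fixed finite subset of $Q$. So we can color the clusters tamely, with finitely many colors, giving any two such clusters different colors. We treat the colors in turn. Clusters of one color are treated simultaneously, and at most one of them affects any given $V_c$.

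*The invariant.* At any time, let $\mu(z)$ be the number of centers $c$ whose radius has been chosen and for which $z\in V_{c,r(c)}$. Put
$$n_j(c)=|\{z\in V_c:\mu(z)\ge j\}|.$$
We maintain the following condition:
$$\text{each cluster increases each }n_j(c),\ 1\le j\le J,\text{ by at most }\alpha_j/\Delta\text{ in total.}\tag{2}$$
As long as (2) holds, we have $n_j(c)\le\alpha_j$ for all $c$ and all $0\le j\le J$.

*Choosing radii in one cluster.* Fix a cluster and treat its centers one at a time. Let $I$ be the set of pairs $(c,j)$ such that $1\le j\le J$ and $c$ is a neighbor of a member of the cluster. Then $\log|I|=O(\log R)$, uniformly over clusters.

Giving the next center $c'$ the radius $r$ increases $n_j(c)$ by
$$\delta_{c,j}(r)=|V_c\cap V_{c',r}\cap\{\mu=j-1\}|\le\delta_{c',j}(r).$$
Put $\beta_j=2J\Delta\alpha_{j-1}/R$. Call $r$ *allowed* if $\delta_{c',j}(r)\le\beta_j$ for all $1\le j\le J$. Since $\sum_r\delta_{c',j}(r)\le\Delta\alpha_{j-1}$, at least $R/2$ radii are allowed. Write $\mathbb E$ for the average over the allowed radii, and put $\xi_{c,j}=\delta_{c,j}/\beta_j$. On allowed radii $0\le\xi_{c,j}\le1$, and
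$$\mathbb E\xi_{c,j}\le\frac{2\Delta}{R\beta_j}\,|V_c\cap V_{c'}\cap\{\mu\ge j-1\}|.\tag{3}$$

Let $u_{c,j}$ be the sum of the realized values of $\xi_{c,j}$ over the steps taken so far in this cluster. Let $v_{c,j}$ be the corresponding sum of the averages $\mathbb E\xi_{c,j}$. For $0\le\xi\le1$ we have $\mathbb E\exp\xi\le1+2\mathbb E\xi\le\exp(2\mathbb E\xi)$. Hence some allowed radius does not increase the potential
$$\sum_{(c,j)\in I}\exp(u_{c,j}-2v_{c,j}).$$
Choose such a radius. The potential starts at $|I|$, so after this step $u_{c,j}\le2v_{c,j}+\log|I|$.

Now sum (3) over the steps so far, including this one. The function $\mu$ only increases, each point lies in at most $\Delta$ sets $V_{c'}$, and $n_{j-1}(c)\le\alpha_{j-1}$ held before this step. Therefore
$$v_{c,j}\le\frac{2\Delta^2\alpha_{j-1}}{R\beta_j}\le\Delta.$$
So this cluster has increased $n_j(c)$ by
$$\beta_ju_{c,j}\le2J\Delta R^{-1/2}(2\Delta+\log|I|)\,\alpha_j\le\alpha_j/\Delta,$$
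since $R$ is large. Thus (2) persists.

*Conclusion.* At the end, $n_J(c)\le\alpha_J<1$ for all $c$, so $\mu\le2e$ everywhere. Equivalently, each set $Fz$ meets at most $2e$ of the chosen spheres $\Sigma_{c,r(c)}$. Let $\Sigma$ be their union. Let $\omega$ send each point of $\Sigma$ to the center of a chosen sphere containing it, and fix all other points. This proves assertion 2.

Take a tame proper coloring of $\Gamma(D(4R+1))$ and order its colors. Let $\pi(z)$ be the center $c$ of least color with $z\in D(r(c))c$. If $\pi(z)\ne\pi(sz)$, these two centers have different colors. By symmetry, suppose $c=\pi(z)$ has the smaller one. Then $sz\notin D(r(c))c$, so $sz\in\Sigma_{c,r(c)}$. This proves assertion 1. ∎

### Passing to the quotient away from the walls

For a countable group $\Lambda$, let $\Xi(\Lambda)$ be the space of maps
$$\xi:(\Lambda\setminus\{1\})\times\Lambda\to\{0,1\}^3\quad\text{with}\quad\xi(t,tv)\ne\xi(t,v)\text{ for all }t,v.$$
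It is compact, metrizable and zero-dimensional. Fix a compatible metric $\operatorname{dist}$.

The action $(g\xi)(t,v)=\xi(t,vg)$ is continuous. It is free because $(t\xi)(t,1)\ne\xi(t,1)$. Any partial map satisfying the constraints on its domain extends greedily to a point of $\Xi(\Lambda)$, since each coordinate is constrained by at most two others.

Call $H\subseteq Q$ *small* if $H\subseteq F_0A_0$ for some finite $F_0\subseteq Q$ and some finitely generated $A_0\le A$. Since $A$ is normal, small sets are closed under finite unions, products and inverses. A small set has finite image in $Q/A$, and its intersection with $A$ lies in a finitely generated subgroup of $A$.

**Proposition 3.5.** *For every small $H\subseteq Q$ and $\varepsilon>0$, there are an integer $J$ and a finitely generated $A_1\le A$ with the following property. For every finite $F\subseteq Q$, there are a tame set $W$ and tame functions*
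$$\psi:\Omega\to Q,\qquad\phi:\Omega\to A_1,\qquad\theta:\Omega\to\Xi(Q/A)$$
*such that, for all $z$:*

* *(i) $|\{\psi(y)y:y\in Fz\cap W\}|\le J$;*
* *(ii) if $g\in F\cap H\cap A$ and $z\notin W$, then $\phi(gz)gz=\phi(z)z$;*
* *(iii) if $g\in F\cap H$ and $z,gz\notin W$, then $\operatorname{dist}(\theta(gz),g\theta(z))<\varepsilon$.*

*Proof.* We may assume that $H$ and $F$ contain $1$. Write $[g]=gA$, and fix a section $v\mapsto\hat v$ of $Q\to Q/A$ with $\hat1=1$.

*Choices independent of $F$.* Choose finite sets $T\subseteq(Q/A)\setminus\{1\}$ and $V_0\subseteq Q/A$, with $1\in V_0$, such that points of $\Xi(Q/A)$ agreeing on $T\times V_0$ are at distance less than $\varepsilon$. The set $V=V_0[H]$ is finite, and $H'=\hat VH\cup\hat T\hat V$ is small. Choose a finite nonempty $S_0\subseteq A$ with $H'H'^{-1}\cap A\subseteq\langle S_0\rangle$. For an integer $k$, put
$$U=\{1\}\cup\{\hat t^{\,i}:t\in T,\ 1\le i\le k\},\qquad S=\{usu^{-1}:u\in U,\ s\in S_0\}.$$

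We have $|S|=O(k)$. So three iterations of $b\mapsto\lceil\log_2b\rceil+1$ take $2^{10e(2|S|)}$ to $O(\log k)$. Each further iteration decreases the value until it reaches $3$. Fix $k$ so large that $k$ iterations reach $3$. Put $A_1=\langle S\rangle$ and $J=2e(|S|)$.

*The walls.* Given $F$, let $F'=\hat V(F\cap H)\cup\hat T\hat V\subseteq H'$. For each pair $g,g'\in F'$ with $[g]=[g']$, write $g'g^{-1}$ as a word in $S_0\cup S_0^{-1}$. For each $u\in U$, this word gives a path in $Q$ from $ug$ to $ug'$ whose steps are left multiplications by elements of $S\cup S^{-1}$. Let $F''$ be the finite set of all vertices of these paths.

Apply Lemma 3.4 to $S$ and $F''F$, obtaining $\Sigma,\omega,\pi,\phi$. Put $W=\{z:F''z\cap\Sigma\ne\emptyset\}$. Choose $\psi$ so that $\psi(z)z\in\omega(F''z\cap\Sigma)$ for $z\in W$. Then (i) holds. Following the paths gives
$$\pi(ugz)=\pi(ug'z)\qquad(z\notin W,\ u\in U,\ g,g'\in F',\ [g]=[g']).\tag{4}$$
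Taking $u=g'=1$ proves (ii).

*The map $\theta$.* Let $t\in T$. We have $\pi(\hat tz)=\phi(\hat tz)\,\hat t\,\phi(z)^{-1}\pi(z)$, and the multipliers range over a finite subset of $A_1\hat tA_1$. By Lemma 3.3, $\Gamma(\{\hat t\})$ has a $2^{10e(2|S|)}$-bit coloring that factors through $\pi$.

Apply Lemma 3.2 to it $k$ times; here each point has just one out-neighbor. We obtain a $3$-bit coloring $\kappa_t$ of $\Gamma(\{\hat t\})$ such that $\kappa_t(z)$ depends only on $\pi(z),\pi(\hat tz),\dots,\pi(\hat t^{\,k}z)$. By (4),
$$\kappa_t(gz)=\kappa_t(g'z)\qquad(z\notin W,\ g,g'\in F',\ [g]=[g']).\tag{5}$$

For $z\notin W$, define $\xi_z(t,v)=\kappa_t(\hat vz)$ on $T\times V$. If $v,tv\in V$, then (5) gives
$$\xi_z(t,tv)=\kappa_t(\hat t\hat vz)\ne\xi_z(t,v).$$
So $\xi_z$ extends to a point $\theta(z)\in\Xi(Q/A)$, which we choose depending only on $\xi_z$. Let $\theta$ be constant on $W$.

Under the hypotheses of (iii), (5) gives $\xi_{gz}(t,v)=\kappa_t(\hat vgz)=\xi_z(t,v[g])$ on $T\times V_0$. This proves (iii). ∎

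## 4. Discarding points that are often near walls

From now on, $G$ acts on $X$ as in Theorem C, with orbit relation $E$. An invariant Borel set is *negligible* if $E$ is hyperfinite on it. By (F1) we may remove countably many negligible sets, and we continue to call the remainder $X$. Borel maps with unspecified target take values in standard Borel spaces.

Fix finite symmetric sets $B_n\ni1$, for $n\geq1$, with $B_n^2\subseteq B_{n+1}$ and $\bigcup_nB_n=G$.

A *gauge* is a Borel map $K$ from $X$ to the finite subsets of $G$ such that $1\in K(x)$, and $g\in K(x)$ implies $g^{-1}\in K(gx)$. Write
$$K[x]=K(x)x,\qquad K^2(x)=\{g'g:g\in K(x),\ g'\in K(gx)\}.$$
Then $K^2$ is also a gauge. Inclusions and unions of gauges are taken pointwise.

A *scale* is a sequence of gauges $(K_n)_{n\ge1}$ with $B_n\subseteq K_n$ and $K_n^2\subseteq K_{n+1}$. The sets $K_n[x]$ are finite, but need not have bounded size as $x$ varies. Note that
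$$g,g'\in K_n(x)\quad\Longrightarrow\quad g'g^{-1}\in K_{n+1}(gx).\tag{6}$$

**Lemma 4.1.** *Let $(K_n)$ be a scale, $J$ an integer, and $(m_i)_{i\geq1}$ positive integers with $m_{i+1}\ge m_i+4$. Let $w_i$ be Borel maps on Borel sets $Z_i\subseteq X$ such that*
$$|w_i(Z_i\cap K_{m_i+3}[x])|\le J\quad\text{for all }x\in X,$$
*and such that $w_i(x)=w_i(x')$ implies $x'\in K_{m_{i+1}-2}[x]$. Then, outside a negligible set, every $x$ satisfies $K_{m_i}[x]\cap Z_i=\emptyset$ for all large $i$.*

*Proof.* Fix a Borel linear order on $X$. The fibers of $w_i$ are finite. Replacing $w_i(x)$ by the least point of its fiber, we may assume $w_i(x)\in K_{m_{i+1}-2}[x]$.

Let $f_i(x)=w_i(y)$, where $y$ is the least point of $Z_i\cap K_{m_i+2}[x]$. If there is no such point, let $f_i(x)=x$. Then $f_i(x)\in K_{m_{i+1}-1}[x]$.

Put $q_0=\mathrm{id}$ and $q_i=f_i\circ q_{i-1}$. By induction, $q_i(x)\in K_{m_{i+1}}[x]$, so $q_i$ is finite-to-one. The relations $q_i(x)=q_i(x')$ increase with $i$. Their union $E'\subseteq E$ is therefore hyperfinite.

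Suppose $K_{m_i}[x]$ meets $Z_i$, and let $y\in K_{m_i}[x]$. Then $y'=q_{i-1}(y)$ lies in $K_{m_i+1}[x]$, so $K_{m_i+2}[y']$ meets $Z_i$. Hence
$$q_i(y)=f_i(y')\in w_i(Z_i\cap K_{m_i+3}[x]).$$
Thus $K_{m_i}[x]$ meets at most $J$ classes of $E'$. If this happens for infinitely many $i$, the whole orbit of $x$ contains at most $J$ classes of $E'$. The union of all orbits with at most $J$ classes of $E'$ is Borel, and is negligible by (F2). ∎

## 5. Proof of Theorem C

For a normal subgroup $N$ of $G$, consider the following statement.

**Property $\mathrm P(N)$.** After removing a negligible set, there are a scale $(K_n)$ and an integer $C\geq1$ such that the following hold for every $n$.

* **(P1)** The set $\bigcup_xK_n(x)$ has finite image in $G/N$.
* **(P2)** There are an integer $n'$ and a Borel map $p$ on $X$ that takes at most $C$ values on each set $(K_n(x)\cap N)x$, such that $p(x')=p(x)$ implies $x'\in(K_{n'}(x)\cap N)x$.
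* **(P3)** For every $\varepsilon>0$ there are Borel maps $\sigma:X\to\mathbb N$ and $\zeta:X\to\Xi(G/N)$ such that $|\sigma(K_n[x])|\le C$ for all $x$, and
$$\operatorname{dist}(\zeta(gx),g\zeta(x))<\varepsilon\quad\text{whenever }g\in K_n(x)\text{ and }\sigma(gx)=\sigma(x).$$

Informally, (P2) bounds the dimension along $N$, and (P3) gives approximate maps to a free $G/N$-space on pieces with bounded overlap.

Property $\mathrm P(G)$ implies Theorem C. Indeed, put $m_1=1$. Given $m_i$, let $w_i$ be the map from (P2) for $n=m_i+3$, and put $m_{i+1}=\max(n,n')+2$. Lemma 4.1 with $Z_i=X$ and $J=C$ then shows that all of $X$ is negligible.

We prove $\mathrm P(N_k)$ by induction on $k\ge1$. Put
$$N=N_{k-1},\qquad N^+=N_k,\qquad Q=G/N,\qquad A=N^+/N,$$
and write $\bar g$ for the image of $g$ in $Q$. If $k=1$, take $K_n=B_n$ and $C=1$. If $k>1$, take $(K_n)$ and $C$ from $\mathrm P(N)$. In both cases (P1) holds.

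### Pulling the walls back to $X$

**Lemma 5.1.** *For every small $H\subseteq Q$ and $\varepsilon>0$, there are an integer $J$ and a finitely generated $A_1\le A$ with the following property. For every $m$ there are $m^*\ge m$, a Borel set $Z\subseteq X$, Borel maps $w,p$ on $X$, and Borel maps $\sigma:X\to\mathbb N$ and $\eta:X\to\Xi(G/N^+)$, such that for all $x,x'$:*

* *(a) $|w(Z\cap K_m[x])|\le J$. If $w(x')=w(x)$, then $x'\in K_{m^*}[x]$.*
* *(b) The map $p$ takes at most $C^2$ values on $\{gx:g\in K_m(x),\ \bar g\in H\cap A\}\setminus Z$. If $p(x')=p(x)$, then $x'=gx$ for some $g\in K_{m^*}(x)$ with $\bar g\in A_1$.*
* *(c) $|\sigma(K_m[x])|\le C$. If $g\in K_m(x)$, $\bar g\in H$, $x,gx\notin Z$ and $\sigma(gx)=\sigma(x)$, then $\operatorname{dist}(\eta(gx),g\eta(x))<\varepsilon$.*

*Proof.* Assume $1\in H$. If $k=1$, let $\Omega=X$, which is setting (B) by the hypothesis on stabilizers. If $k>1$, let $\Omega=\Xi(Q)$, which is setting (C).

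Apply Proposition 3.5 to $HH^{-1}$ and $\varepsilon$, obtaining $J_0$ and $A_1$, and put $J=C^2J_0$. Given $m$, let $F$ be the finite image of $\bigcup_xK_{m+1}(x)$ in $Q$, and obtain $W,\psi,\phi,\theta$.

If $k=1$, take $Z=W$, $w(x)=\psi(x)x$, $p(x)=\phi(x)x$, $\eta=\theta$, and $\sigma$ constant. Then (a), (b) and (c) follow from (i), (ii) and (iii), because $\psi$ and $\phi$ have finite range.

Suppose $k>1$. By compactness, the tame functions $1_W,\psi,\phi,\theta$ agree at any two sufficiently close points. So (P3) with $n=m+1$ provides $\sigma$ and $\zeta$ with the following property:

> (∗) If $g\in K_{m+1}(x)$ and $\sigma(gx)=\sigma(x)$, then $1_W,\psi,\phi,\theta$ take the same values at $\zeta(gx)$ as at $\bar g\zeta(x)$.

Put $Z=\zeta^{-1}(W)$ and $\eta=\theta\circ\zeta$. Then (c) follows from (∗) and (iii).

Lift $\psi\circ\zeta$ and $\phi\circ\zeta$ to Borel maps $\Psi,\Phi:X\to B_l$, for some $l\ge m+1$. Take $p_0$ and $n'$ from (P2) with $n=l+2$. By (6):

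> (∗∗) If $U\subseteq K_{l+1}(x)$ lies in one coset of $N$, then $|p_0(Ux)|\le C$.

Define
$$w(x)=p_0(\Psi(x)x),\qquad p(x)=p_0(\Phi(x)x),\qquad m^*=\max(l,n')+2.$$
If $p(x')=p(x)$, then $x'=\Phi(x')^{-1}u\Phi(x)x$ for some $u\in K_{n'}(\Phi(x)x)\cap N$. This proves the second assertion of (b). The same argument proves the second assertion of (a).

For the first assertion of (a), fix one of the at most $C$ values of $\sigma$ on $K_m[x]$. Take $x_0\in K_m[x]$ with this value, and put $z_0=\zeta(x_0)$. Every $y\in Z\cap K_m[x]$ with this value is $gx_0$ for some $g\in K_{m+1}(x_0)$.

By (∗), we have $\bar gz_0\in W$, and the element $\Psi(y)g\in K_{l+1}(x_0)$ has image $\psi(\bar gz_0)\bar g$ in $Q$. By (i) and freeness of the action on $\Omega$, there are at most $J_0$ such images. By (∗∗), these points $y$ give at most $CJ_0$ values of $w$. Summing over the values of $\sigma$ proves (a).

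For the first assertion of (b), fix a value of $\sigma$ on the set in question. Take $x_0$ in that set with this value, and put $z_0=\zeta(x_0)\notin W$. Any other such point is $y=gx_0$ with $g\in K_{m+1}(x_0)$ and $\bar g\in HH^{-1}\cap A$.

By (∗), (ii) and freeness, the image of $\Phi(y)g$ in $Q$ is $\phi(\bar gz_0)\bar g=\phi(z_0)$. By (∗∗), these points give at most $C$ values of $p$. Summing over the values of $\sigma$ proves (b). ∎

### Removing the walls

Call a gauge $L$ *admissible* if both of the following hold:

* the image of $\bigcup_xL(x)$ in $Q$ is small;
* there is a nondecreasing $f:\mathbb N\to\mathbb N$ such that, for every $x$ and all sufficiently large $n$,
$$L(y)\subseteq K_{f(n)}(y)\quad\text{for all }y\in K_n[x].\tag{7}$$

The threshold for $n$ may depend on $x$, but $f$ may not. Each constant gauge $B_b$ is admissible.

**Lemma 5.2.** *Let $L$ be admissible, $\varepsilon>0$ and $b\ge1$. After removing a negligible set, there are an admissible gauge $L'\supseteq L^2\cup B_b$, a Borel map $p$ on $X$, and Borel maps $\sigma:X\to\mathbb N$ and $\zeta:X\to\Xi(G/N^+)$, such that for all $x,x'$:*

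1. *The map $p$ takes at most $3C^2$ values on $(L(x)\cap N^+)x$. If $p(x')=p(x)$, then $x'\in(L'(x)\cap N^+)x$.*
2. *$|\sigma(L[x])|\le3C$. If $g\in L(x)$ and $\sigma(gx)=\sigma(x)$, then $\operatorname{dist}(\zeta(gx),g\zeta(x))<\varepsilon$.*

*Proof.* Let $H$ be the image of $\bigcup_xL(x)$ in $Q$. Take $J$ and $A_1$ from Lemma 5.1 for $H$ and $\varepsilon$. We may assume $f(n)\ge n$ in (7). Put $f_1=f+1$, and write $f_1^{\circ i}$ for its $i$-th iterate.

Choose integers $m_i\ge f_1^{\circ(i+1)}(i)$, for $i\ge1$, recursively. Given $m_i$, apply Lemma 5.1 with $m=m_i+3$ to obtain $m_i^*,Z_i,w_i,p_i,\sigma_i,\eta_i$, and require $m_{i+1}\ge m_i^*+2$.

The bound $J$ does not depend on $i$, so Lemma 4.1 applies. After removing a negligible set,
$$K_{m_i}[x]\cap Z_i=\emptyset\quad\text{for every }x\text{ and all large }i.\tag{8}$$

*A slowly varying choice of index.* Let $\rho$ be the path metric, possibly infinite, of the graph joining each $x$ to the points of $L[x]$. Put
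$$Y_i=Z_i\cup\{y:L(y)\not\subseteq K_{m_i}(y)\}.$$
We claim that, for every $x$ and all large $i$,
$$\rho(y,Y_i)>i\quad\text{for all }y\in K_i[x].\tag{9}$$
By (7), for large $n$, one step in the graph leads from $K_n[x]$ into $K_{f_1(n)}[x]$. So for large $i$, all points within distance $i$ of $K_i[x]$ lie in $K_n[x]$, where $n=f_1^{\circ i}(i)$. Since $n\le f(n)\le m_i$, (7) and (8) show that $K_n[x]$ misses $Y_i$. This proves (9).

Define
$$h(x)=2+\max\Big(0,\ \sup_{i\ge1}\big(i-\rho(x,Y_i)\big)\Big).$$
By (9), this Borel function is finite. It has three properties:

* **(h1)** $|h(x)-h(y)|\le1$ for $y\in L[x]$.
* **(h2)** $x\notin Y_i$ whenever $i\ge h(x)-1$.
* **(h3)** For every $x$ and all large $n$, we have $h\le n+1$ on $K_n[x]$.

The first two are immediate from the definition. For (h3), the terms with $i\ge n$ are negative on $K_n[x]$ by (9), and the other terms are at most $n-1$.

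*The maps.* Identifying $\mathbb N^2$ with $\mathbb N$, set
$$p(x)=(h(x),p_{h(x)}(x)),\qquad\sigma(x)=(h(x),\sigma_{h(x)}(x)),\qquad\zeta(x)=\eta_{h(x)}(x).$$
By (h1), $h$ takes at most three values on $L[x]$. For each such value $i$, (h2) gives $L(x)\subseteq K_{m_i}(x)$. Also by (h2), every $y$ with $h(y)=i$ lies outside $Z_i$. So Lemma 5.1(b) gives the bound $3C^2$ in assertion 1, and Lemma 5.1(c) gives assertion 2.

*The new gauge.* Define a gauge $M$ by
$$M(x)=\{g\in K_{m_{h(x)+1}}(x):h(gx)=h(x),\ \bar g\in A_1\},$$
and put $L'=L^2\cup B_b\cup M$. We have $M(x)\subseteq N^+$. By Lemma 5.1(b), $p(x')=p(x)$ implies $x'\in M[x]$. This completes assertion 1.

It remains to check that $L'$ is admissible. Its image in $Q$ lies in the small set $HH\cup\bar B_b\cup A_1$. By (h1) and (h2), $L(y)\subseteq K_{m_{h(x)}}(y)$ for all $y\in L[x]$. Therefore
$$L'(x)\subseteq K_{\max(b,\,m_{h(x)+1})}(x).$$
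By (h3), $L'$ satisfies (7) with the function $n\mapsto\max(b,m_{n+2})$. ∎

### Completing the induction

Start with $L_1=B_1$. Given $L_n$, apply Lemma 5.2 with $\varepsilon=1/n$ and $b=n+1$, and let $L_{n+1}$ be the resulting gauge. In total this removes countably many negligible sets.

On the remainder, $(L_n)$ is a scale. We check that it witnesses $\mathrm P(N^+)$ with constant $3C^2$.

* (P1) holds because small sets have finite image in $Q/A=G/N^+$.
* (P2) is assertion 1 of Lemma 5.2, with $n'=n+1$.
* (P3), for given $n$ and $\varepsilon$, follows from assertion 2 at any stage $j\ge n$ with $1/j<\varepsilon$.

By induction $\mathrm P(G)$ holds. This proves Theorem C, and hence Theorems A and B. ∎
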